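\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage{algorithm,algpseudocode,thm-restate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newcommand{\MMS}{\textsf{MMS}}
\newcommand{\R}{\mathcal R}
\newcommand{\Rt}{\widetilde{\mathcal R}}

\title{A $4/5$ Maximin Share Guarantee for Additive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When indivisible goods are divided among agents with additive valuations, it may be impossible to give everyone her maximin share (\MMS). The largest fraction known to be achievable in every instance was recently raised to $\frac{10}{13}$ by Heidari, Kaviani, Seddighin and Shahrezaei, and then to $\frac79$ by Huang and Zhou. We prove that a $\frac45$-\MMS{} allocation always exists and can be computed in strongly polynomial time. For $n$ agents our existence bound is $\frac{24n}{30n-1}$. Together with a recent result for large $n$, this shows that the optimal constant is strictly greater than $\frac45$.
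\end{abstract}

\tableofcontents

\section{Introduction}

We study the division of $m$ indivisible goods among $n$ agents with non-negative additive valuations. An agent cannot always be given a $1/n$ fraction of her total value, and Budish~\cite{Bud11} proposed the \emph{maximin share} as a substitute. It is the largest value she can secure by splitting the goods into $n$ bundles and keeping the worst one. Kurokawa, Procaccia and Wang~\cite{KPW18} showed that these shares cannot always be met simultaneously, but that $\frac23$ of each share can. The best possible fraction has been open since then.

Ghodsi et al.~\cite{GHSSY18} obtained $\frac34$. The bound was raised to $\frac34+\Omega(\frac1n)$ in~\cite{GT21,AGST23}, and to $\frac34+\frac3{3836}$ by Akrami and Garg~\cite{AG24}. Heidari, Kaviani, Seddighin and Shahrezaei~\cite{HKSS26} then reached $\frac{10}{13}$. The best bound before this work is $\frac79$, due to Huang and Zhou~\cite{HZ26}, whose algorithm is strongly polynomial.

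In this paper we give a strongly polynomial algorithm with guarantee $\frac45$. We also prove that $\frac{24n}{30n-1}$-\MMS{} allocations exist, and deduce that $(\frac45+c)$-\MMS{} allocations exist for an absolute constant $c>0$. We do not determine the optimal constant.

\subsection{Further Related Work}

Feige, Sapir and Tauber~\cite{FST21} showed that no fraction above $\frac{39}{40}$ can be guaranteed, and Ezra and Garbuz~\cite{EG26} lowered this to $\frac{20}{21}$.

For \emph{few agents or few valuations}, the known guarantees include $\frac{11}{12}$ for three agents~\cite{FN22}, $\frac45$ for four agents~\cite{GHSSY18}, and $\frac45$ for two types of agents~\cite{SG25}.

For \emph{many agents}, Feige and Grinberg~\cite{FG26a} and, independently, Lin et al.~\cite{LLTWZ26} proved that the achievable fraction tends to $1$ as $n\to\infty$. The convergence is slow: a loss of $\Omega(1/\log n)$ is unavoidable~\cite{FG26b}. These results concern sufficiently large $n$ and do not by themselves improve the bound for all instances.

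\section{Basic Notations}\label{sec:notation}

An instance consists of a set $N$ of $n$ agents, a set $M$ of $m$ goods, and an additive valuation $v_i:2^M\to\mathbb R_{\ge0}$ for each agent $i$. We write $v_i(g)$ for $v_i(\{g\})$. The maximin share of agent $i$ is
\[
\Psi_i=\max_{(P_1,\dots,P_n)}\ \min_j v_i(P_j),
\]
where the maximum is over the partitions of $M$ into $n$ bundles. An allocation is \emph{$\alpha$-\MMS} if each agent $i$ values her bundle at $\alpha\Psi_i$ or more. An instance is \emph{ordered} if $M=\{g_1,\dots,g_m\}$ and $v_i(g_1)\ge\dots\ge v_i(g_m)$ for every $i$.

\begin{theorem}[\cite{BL16,BK20}]\label{thm:ordered}
Sorting each agent's values turns an instance into an ordered instance with the same maximin shares. A picking sequence converts any allocation of the ordered instance into an allocation of the original one in which no agent has lower value.
\end{theorem}

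We therefore consider only ordered instances. Note that $\Psi_i=0$ exactly when $v_i(g_n)=0$. Removing such agents does not lower the other shares, and our guarantees do not get worse as $n$ decreases, so we assume $\Psi_i>0$ for all $i$. By adding worthless goods we also assume $m>4n$.

\subsection{Algorithm Structure and Notation}

The algorithm receives a \emph{target} $\tau_i>0$ for each agent and tries to give her $\frac45\tau_i$. We call the target \emph{modest} if
\[
\Psi_i\ge\Bigl(1-\frac1{30n}\Bigr)\tau_i .
\]
Within a run we \textbf{scale each valuation so that $\tau_i=15$}. A bundle is \emph{acceptable} to an agent if she values it at $12$ or more. When the agent is fixed we write $v$ for her valuation. For her, a good is a \emph{pebble} if its value is greater than $3$, and it is \emph{dust} if its value is at most $1$. The total value of the dust in a set $S$ is denoted by $d(S)$.

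The algorithm has a \emph{reduction phase} and a \emph{division phase}. After each reduction we update $n$ and $M$ and renumber the goods. During the division phase, $n$, $M$ and $g_1,g_2,\dots$ stay as they were when the reductions ended. The goods $g_1,\dots,g_{2n}$ are then called \emph{heads}, and the others are \emph{tail goods}.

\section{Highlights of Techniques}\label{sec:highlights}

\subsection{Algorithmic Overview}

The reduction phase uses known rules to allocate bundles of at most four goods. The division phase replaces the usual common bag-filling process by rounds of the \emph{lone divider} method~\cite{Kuh67,AS22}. In a round, one agent forms as many bundles as there are remaining agents, all acceptable to her. Some of these are allocated, in such a way that the agents who stay find all allocated bundles unacceptable. A run \emph{fails} if the divider does not manage to form her bundles. We show that this never happens to a divider with a modest target, which leads to our main result.

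\begin{restatable}{theorem}{maintheorem}\label{thm:main}
Every instance with $n$ agents and additive valuations has a $\frac{24n}{30n-1}$-\MMS{} allocation. In particular, it has a $\frac45$-\MMS{} allocation.
\end{restatable}

\subsection{Techniques}

With unrestricted bundles, the usual lone divider analysis gives a fraction that tends to $\frac23$~\cite{KPW18,Qin26}. Hosseini, Searns and Segal-Halevi~\cite{HSS22} strengthened the method, for ordinal approximations, by restricting how the divider may spread the most valuable goods. We build on that idea as follows.

\begin{itemize}
\item \textbf{Two nested families of bundles.} As in~\cite{AG24,HKSS26}, agents are classified by their value for $g_{2n+1}$, and we use the colors red and green of~\cite{HKSS26}. A red divider must pair the heads as $\{g_j,g_{2n+1-j}\}$, which are the bags of Garg and Taki~\cite{GT21}. A green divider may put any two heads in a bundle. Red agents divide first. Thus a red agent never faces the looser family, which could force her to put two heads of value almost $12$ together. Green agents tolerate both families. The number of agents of each color plays no role.

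\item \textbf{A bonus for dust.} One reduction can lower an agent's share. Heidari et al.~\cite{HKSS26} observed that this forces a gap in her values. We use the gap to define a superadditive function, which credits a packet of dust with the value of a pebble, and for which no reduction causes a loss.

\item \textbf{Calibration after a failure.} We refute a failure by reweighting the goods, extending the calibration functions of~\cite{HKSS26}. The weights are chosen according to how the divider failed, and may exceed the true values.

\item \textbf{A constant margin.} Our counting arguments survive the addition of imaginary goods of total value $\frac12$. This gives the dependence on $n$ in Theorem~\ref{thm:main}. It also lets us run the target-lowering scheme of Huang and Zhou~\cite{HZ26} with a fixed step and no loss in the ratio. The terms \emph{witness} and \emph{pebble} are also taken from their paper.
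\end{itemize}

\subsection{Organization of the Paper}

Section~\ref{sec:reductions} treats the reductions and Section~\ref{sec:calibration} the calibrations. Section~\ref{sec:algorithm} presents the algorithm. Red and green dividers are analyzed in Sections~\ref{sec:red} and~\ref{sec:green}, and Section~\ref{sec:together} completes the proofs.

\section{Reductions}\label{sec:reductions}

We use five rules. Each names a bundle, and it \emph{applies} if some remaining agent finds that bundle acceptable. One such agent then leaves with the bundle.
\begin{itemize}
\item For $k=0,1,2,3$, rule $\R^k$ names $\{g_{kn-k+1},\dots,g_{kn+1}\}$.
\item Rule $\Rt$ names $\{g_1,g_x\}$, where $x\ge2n+1$ is the largest index for which some agent finds this pair acceptable. If there is no such index, the rule does not apply.
\end{itemize}
The rules $\R^k$ are standard~\cite{GT21,AG24}. Rule $\Rt$ is the dynamic version, from~\cite{HKSS26}, of a rule in~\cite{GT21}. We always use the first applicable rule in the order $\R^0,\R^1,\R^2,\R^3,\Rt$. Every rule preserves $m>4n$, so all indices are defined.

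\begin{observation}\label{obs:irreducible}
If no rule applies, then the valuation $v$ of every remaining agent satisfies
\[
v(g_n)+v(g_{n+1})<12,\qquad v(g_{2n+1})<4,\qquad v(g_{3n+1})<3,\qquad v(g_1)+v(g_{2n+1})<12 .
\]
\end{observation}

Fix an agent. For the analysis only, we give her a finite set $\Phi$ of \emph{phantom goods} with $v(\Phi)\le\frac12$. They count as dust, have no index, and are never allocated. Given a set function $u$ and a set $S\subseteq M$, a \emph{$(u,k)$-cover} of $S$ is a partition of $S\cup\Phi$ into $k$ bundles $P$, each with $u(P)\ge15$.

\begin{definition}\label{def:witness}
A \emph{witness} for the agent is a $(u,n)$-cover of $M$ of one of two kinds. In a \emph{plain} witness, $u=v$. In a \emph{gapped} witness,
\[
u(S)=u_{\gamma,\omega}(S):=v(S)+(\omega-\gamma)\Bigl\lfloor\frac{d(S)}\gamma\Bigr\rfloor
\]
for some $3\le\gamma<\omega<4$ such that
\begin{enumerate}[label=\textup{(G\arabic*)},nosep]
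\item every good of $M$ has value at most $\gamma-3$ or at least $\omega$, and
\item $v(g_{2n})\ge\omega$.
\end{enumerate}
\end{definition}

Note that $u_{\gamma,\omega}\ge v$, and that lowering $\gamma$ or raising $\omega$ does not decrease $u_{\gamma,\omega}$.

\begin{observation}\label{obs:u}
The function $u$ of a witness has the following properties.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $u(S\cup T)\ge u(S)+u(T)$ for disjoint $S$ and $T$.
\item Removing a good $g$ from a set lowers $u$ by exactly $v(g)$ if $g$ is not dust, and by at most $v(g)+1$ otherwise.
\item Replacing a good of $M$ by a good of smaller index does not lower $u$.
\end{enumerate}
\end{observation}
\begin{proof}
Part (a) holds because the floor is superadditive. Removing one dust good lowers the floor by at most one, and $\omega-\gamma<1$, which gives (b). In (c), the only case to check is that the witness is gapped and dust is replaced by a good that is not dust. By (G1), $v$ then rises by more than $2$, while the second term of $u$ falls by less than $1$.
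\end{proof}

\begin{lemma}\label{lem:pair}
Let $u$ be the function of a witness, let $S$ have a $(u,k)$-cover with $k\ge2$, and let $g,g'\in S$ be distinct. Suppose that $v(g)+v(g')\le15$ and neither good is dust, or that $v(g)+v(g')\le13$. Then $S\setminus\{g,g'\}$ has a $(u,k-1)$-cover.
\end{lemma}
\begin{proof}
Merge two bundles whose union contains $g$ and $g'$, and delete these two goods. By Observation~\ref{obs:u}, the resulting bundle has $u$-value at least $30-15$.
\end{proof}

\begin{lemma}\label{lem:witness}
An agent with a modest target has a witness as long as she remains in the reduction phase, and also at its end.
\end{lemma}
\begin{proof}
Initially her scaled share is at least $15-\frac1{2n}$. Adding a phantom good of value $\frac1{2n}$ to each bundle of a maximin partition gives a plain witness.

Suppose she has a witness and a bundle $B$ goes to another agent, so $n\ge2$. Condition (G1) survives the removal of any goods. Condition (G2) survives as well, since every rule removes at most two of $g_1,\dots,g_{2n}$. It remains to find a cover of $M\setminus B$ with $n-1$ bundles. This is immediate if $B$ lies inside one bundle of the cover: we discard that bundle and add its other goods to any other bundle.

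\emph{Rule $\R^k$.} Some bundle $P$ contains at least $k+1$ of $g_1,\dots,g_{kn+1}$, and $B$ consists of the last $k+1$ of these goods. Exchange each good of $B\setminus P$ for a distinct good of $P\setminus B$ of smaller index. By Observation~\ref{obs:u}(c), no bundle other than $P$ loses $u$-value. Now $B\subseteq P$, and we discard $P$.

\emph{Rule $\Rt$.} Since $\R^0$ and $\R^2$ do not apply, $v(g_1)<12$ and $v(g_x)<4$. If $v(B)\le15$, then Lemma~\ref{lem:pair} applies, because $v(B)<13$ when $g_x$ is dust.

Now let $v(B)>15$. Then $v(g_1)>11$ and $v(g_x)>3$. The choice of $x$ gives $v(g_{x+1})<12-v(g_1)<1$, where we put $v(g_{x+1})=0$ if $g_x$ is the last good. Set $\gamma'=3+v(g_{x+1})$ and $\omega'=v(g_x)$. Then
\[
3\le\gamma'<15-v(g_1)<\omega'<4,
\]
and $(\gamma',\omega')$ satisfies (G1) and (G2). If the witness was already gapped with parameters $(\gamma,\omega)$, its condition (G1) gives $\gamma'\le\gamma$ and $\omega'\ge\omega$. So in either case the same partition is a gapped witness for $u'=u_{\gamma',\omega'}$.

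We may assume that $g_1$ and $g_x$ lie in different bundles $P$ and $Q$. The set $R=P\setminus\{g_1\}$ has $u'(R)\ge15-v(g_1)>\gamma'$. Hence $R$ contains a good of value at least $\omega'$, or it consists of dust and $d(R)\ge\gamma'$. Either way $u'(R)\ge\omega'$. The bundle $(Q\setminus\{g_x\})\cup R$ therefore has $u'$-value at least $15$, and it replaces $P$ and $Q$.
\end{proof}

\section{Calibration}\label{sec:calibration}

A \emph{calibration} is a function $f:\mathbb R_{\ge0}\to\mathbb R_{\ge0}$. It assigns to a set $S$ the \emph{weight} $f(S)=\sum_{g\in S}f(v(g))$. We need calibrations under which every bundle of a cover is heavy. For the following family, this can be checked by finitely many inequalities.

\begin{definition}\label{def:anchors}
An \emph{anchor} is a pair $(t_j,w_j)$ with $1\le w_j\le t_j$. Its \emph{weight} is $w_j$ and its \emph{loss} is $t_j-w_j$. A finite set of anchors defines the calibration
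\[
f(t)=\min\Bigl\{t,\ \min_j\bigl(w_j+\max\{0,t-t_j\}\bigr)\Bigr\}.
\]
The anchors \emph{support} a number $W\le15$ if every multiset of them with total weight less than $W$ has total loss at most $15-W$.
\end{definition}

Thus $f(t)\le w_j$ for $t\le t_j$, and $f(t)\le t-(t_j-w_j)$ for $t\ge t_j$. Also, $f(t)=t$ for $t\le1$.

\begin{lemma}\label{lem:anchors}
Let $f$ be defined by anchors that support $W$, and let $\lambda\ge0$ satisfy $f(3+\lambda)\le3$. Then every bundle $P$ with $v(P)+\lambda\lfloor d(P)/3\rfloor\ge15$ has $f(P)\ge W$.
\end{lemma}
\begin{proof}
Let $q=\lfloor d(P)/3\rfloor$. Scale down the dust in $P$ so that its total value drops by $3q$, and add $q$ goods of value $3+\lambda$. The weight does not increase, and the value is now at least $15$.

For each good whose value $t$ has $f(t)<t$, choose an anchor attaining the minimum in Definition~\ref{def:anchors}. For this anchor, $f(t)\ge w_j$ and $t-f(t)\le t_j-w_j$. If the chosen anchors have total weight at least $W$, so does the bundle. Otherwise their total loss is at most $15-W$, and the bundle again has weight at least $W$.
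\end{proof}

\section{\texorpdfstring{A $(\frac45)$-\MMS{}}{A (4/5)-MMS} Allocation Algorithm}\label{sec:algorithm}

When the reductions end, we call a remaining agent $i$ \emph{red} if $v_i(g_{2n+1})\le3$, and \emph{green} otherwise. Colors do not change afterwards. Algorithm~\ref{alg:main} describes one run.

\begin{algorithm}[ht]
\caption{\textsc{Allocate}}\label{alg:main}
\textbf{Input:} an ordered instance and targets $(\tau_i)_{i\in N}$\\
\textbf{Output:} an acceptable bundle for every agent, or the name of a divider who failed
\begin{algorithmic}[1]
\State While agents remain and some rule applies, use the first applicable rule
\State Fix the heads, the tail goods and the colors
\While{$r\ge1$ agents remain}
\State Choose a remaining agent $i$ as the divider, a red one if possible
\State She forms $r$ disjoint bundles of unallocated goods, each with exactly two heads
\Statex \hspace{\algorithmicindent}(by Algorithm~\ref{alg:red} if she is red, and by Algorithm~\ref{alg:green} if she is green)
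\State If one of them is unacceptable to her, stop and report that $i$ failed
\State Allocate bundles along the matching of Lemma~\ref{lem:matching}, and dissolve the others
\EndWhile
\State Give any leftover goods to an arbitrary agent
\end{algorithmic}
\end{algorithm}

The next lemma is the standard step of the lone divider method~\cite{Kuh67,AS22}.

\begin{lemma}\label{lem:matching}
Consider $r\ge1$ agents and $r$ bundles, all acceptable to one of the agents. There is a nonempty matching of agents to acceptable bundles such that no unmatched agent finds a matched bundle acceptable.
\end{lemma}
\begin{proof}
If there is a perfect matching, use it. Otherwise let $\Gamma(X)$ denote the set of bundles acceptable to some agent of $X$, and take a maximal set $X$ with $|\Gamma(X)|<|X|$. It omits the agent who accepts every bundle. By maximality, every set $X'$ of agents outside $X$ has $|\Gamma(X')\setminus\Gamma(X)|\ge|X'|$. By Hall's theorem, the agents outside $X$ can be matched to bundles outside $\Gamma(X)$.
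\end{proof}

Such a matching can be found in polynomial time~\cite{AS22}. The following observation is all that we use about earlier rounds.

\begin{observation}\label{obs:history}
Every bundle allocated in an earlier round of the division phase contains exactly two heads and is worth less than $12$ to the current divider. If the current divider is red, all earlier dividers were red.
\end{observation}

\section{Algorithm~\ref{alg:red}: Red Dividers}\label{sec:red}

For $1\le j\le n$, let $A_j=\{g_j,g_{2n+1-j}\}$ be the $j$-th \emph{bag}. Red dividers never split a bag. So when a red agent divides, the unallocated heads form $r$ whole bags.

\begin{algorithm}[ht]
\caption{\textsc{Red-Divide}}\label{alg:red}
\begin{algorithmic}[1]
\For{each unallocated bag $A_j$, in increasing order of $j$}
\State While the bundle is unacceptable and a tail good is available, add one to it
\EndFor
\end{algorithmic}
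\end{algorithm}

\begin{lemma}\label{lem:red}
A red agent who has a witness at the end of the reductions never fails as a divider.
\end{lemma}
\begin{proof}
Let $\gamma=3+v(g_{2n+1})\in[3,6]$. By Observation~\ref{obs:irreducible}, $v(g_1)<15-\gamma$. If the witness is gapped, then (G1) shows that its first parameter is at least $\gamma$. We may lower that parameter, and so assume $u=u_{\gamma,\omega}$.

Suppose she fails. Then no tail good is left, so her bundles and those allocated in earlier rounds form a partition $B_1,\dots,B_n$ of $M$ with $A_j\subseteq B_j$. For each $j$,
\[
B_j=A_j\qquad\text{or}\qquad v(B_j)<12+v(g_{2n+1})=9+\gamma .
\]
Moreover, $v(B_n)<12$. Indeed, $B_n$ was allocated earlier, or it is the bundle on which the tail ran out, or it still equals $A_n=\{g_n,g_{n+1}\}$.

\paragraph{The calibration.}
Let $y$ be the largest of the following numbers: $\gamma$; the parameter $\omega$, if the witness is gapped; and $v(g_{2n+1-j})$, for each $j$ with $v(A_j)>15$. Since $v(g_{n+1})<6$, we have $\gamma\le y\le6$. Put $\kappa=y/\gamma$, so that $1\le\kappa\le y/3$, and define
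\[
f(t)=\begin{cases}
\kappa t,&0\le t\le\gamma,\\
y,&\gamma\le t\le y,\\
t,&y\le t\le15-y,\\
15-y,&t\ge15-y.
\end{cases}
\]
We have $f(t)\le\kappa t$ for all $t$, and $f(t)\le t$ for $t\ge y$.

\paragraph{Every witness bundle $P$ has weight at least $15$.}
If no good of $P$ is worth more than $15-y$, then $f(P)\ge v(P)+(\kappa-1)d(P)\ge u(P)\ge15$. Otherwise remove one such good and call the rest $R$. Then $u(R)\ge15-v(g_1)>\gamma$. This implies $v(R)\ge\gamma$, because $u$ and $v$ agree on sets of value less than $\gamma$. Either $R$ has a good of value at least $\gamma$, or $f(R)=\kappa v(R)$. In both cases $f(R)\ge y$, so $f(P)\ge15$. Consequently,
\begin{equation}\label{eq:redlower}
f(M\cup\Phi)\ge15n .
\end{equation}

\paragraph{Every $B_j$ has weight at most $15$.}
First let $B_j=A_j$. If its smaller good is worth at most $y$, then $f(B_j)\le(15-y)+y$. Otherwise $f(B_j)\le v(A_j)\le15$ by the definition of $y$.

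Now let $v(B_j)<9+\gamma$. If $\kappa=1$, then $f(B_j)\le v(B_j)<15$. If $\kappa>1$, then at least one of the following holds:
\begin{enumerate}[label=(\roman*),nosep]
\item $v(g_j)>15-y$;
\item both goods of $A_j$ are worth at least $y$.
\end{enumerate}
Indeed, if $y=\omega$, then (ii) follows from (G2). Otherwise $y=v(g_{2n+1-\ell})$ for some $\ell$ with $v(A_\ell)>15$. Then (i) holds for $j\le\ell$ and (ii) holds for $j\ge\ell$. Note that (ii) holds for $j=n$ in both situations.

Under (i), the goods of $B_j$ other than $g_j$ are worth less than $\gamma+y-6\le\gamma$ in total. Thus $f(B_j)\le15-y+\kappa\gamma=15$. Under (ii),
\begin{equation}\label{eq:inner}
f(B_j)\le v(A_j)+\kappa\bigl(v(B_j)-v(A_j)\bigr)\le2y+\kappa\bigl(v(B_j)-2y\bigr),
\end{equation}
which is less than $3y+\kappa(9-2y)$. For $y\ge\frac92$ this is at most $9+y\le15$. For $y<\frac92$ it is at most $6y-\frac23y^2\le\frac{27}2$.

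\paragraph{The bundle $B_n$ has room for $\Phi$.}
We have $v(B_n\cup\Phi)<\frac{25}2$. If $\kappa=1$, this also bounds the weight. If $\kappa>1$, the estimate~\eqref{eq:inner} applies to $B_n\cup\Phi$ and gives
\[
f(B_n\cup\Phi)<2y+\frac y3\Bigl(\frac{25}2-2y\Bigr)\le\frac{37^2}{96}<15 .
\]
Hence $f(M\cup\Phi)<15n$, contradicting~\eqref{eq:redlower}.
\end{proof}

\section{Algorithm~\ref{alg:green}: Green Dividers}\label{sec:green}

Fix a green divider, and write $Z=v(g_{2n+1})=3+\lambda$. By Observation~\ref{obs:irreducible}, $0<\lambda<1$, every head has value in $[Z,12-Z)$, and $M$ contains at most $3n$ pebbles. Every tail good has value at most $Z$. A head is \emph{big} if its value exceeds $6$, and \emph{small} otherwise.

The \emph{nested pairing} of an even number of heads matches the first with the last, the second with the second to last, and so on, in the common order. In Algorithm~\ref{alg:green}, all choices are among \emph{available} goods, meaning those that are unallocated and not yet placed in a bundle. Steps that add tail goods end when none is available.

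\begin{algorithm}[ht]
\caption{\textsc{Green-Divide}}\label{alg:green}
\begin{enumerate}[leftmargin=3em,itemsep=1pt,topsep=3pt]
\item[(0)] While two heads have total value in $[12,15-\lambda]$, make them a bundle. If no head is left, stop.
\end{enumerate}
\textbf{Case 1: no two available heads form an acceptable bundle.}
\begin{enumerate}[leftmargin=3em,itemsep=1pt,topsep=3pt]
\item[(1a)] Put the two most valuable heads in a bundle $L$. Form the nested pairing of the others.
\item[(1b)] Go through these pairs in non-decreasing order of value, and add the most valuable tail good to each. Call the results \emph{triples}; a missing third good counts as a good of value $0$.
\item[(1c)] For each triple in turn, keep adding the most valuable tail good while it is unacceptable.
\item[(1d)] Add all remaining tail goods to $L$.
\end{enumerate}
\textbf{Case 2: otherwise.}
\begin{enumerate}[leftmargin=3em,itemsep=1pt,topsep=3pt]
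\item[(2a)] While two heads have total value in $[12,15]$, make them a bundle.
\item[(2b)] While the two most valuable small heads and the most valuable tail good exist and are together acceptable, make them a bundle.
\item[(2c)] Form the nested pairing of the remaining heads.
\item[(2d)] While the least valuable bundle from (2c) is unacceptable, add the most valuable tail good to it.
\end{enumerate}
\end{algorithm}

For the rest of this section, \textbf{suppose that the divider has a witness at the end of the reductions, and that she fails}. All tail goods have then been used. So her bundles and those allocated in earlier rounds form a partition $\mathcal B$ of $M$ into $n$ bundles, each with two heads. In Case~1 we have $v(L)<12$: either $L$ is the bundle that failed, or the tail ran out earlier and $L$ is just a pair. We will reach a contradiction in both cases.

\subsection{Two Counting Bounds}

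If the witness is gapped, (G1) gives $\omega\le Z$. Thus for both kinds of witness,
\begin{equation}\label{eq:ubar}
u(S)\le v(S)+\lambda\Bigl\lfloor\frac{d(S)}3\Bigr\rfloor\le\bar v(S):=v(S)+\frac\lambda3\,d(S).
\end{equation}

\begin{lemma}\label{lem:volume}
We have $\bar v(M)\ge15n-\frac23$. Every unacceptable $B\in\mathcal B$ has $\bar v(B)<\frac{40}3$, and every $B\in\mathcal B$ has $\bar v(B)\le\max\{15,v(B)\}$. Consequently, some bundle of $\mathcal B$ has value greater than $15$.
\end{lemma}
\begin{proof}
The first claim follows from~\eqref{eq:ubar}, since $\bar v$ is additive and $\bar v(\Phi)\le\frac23$. If $v(B)<12$, then $d(B)<12-2Z=6-2\lambda$, and so $\bar v(B)<12+\frac\lambda3(6-2\lambda)\le\frac{40}3$.

An acceptable bundle of $\mathcal B$ received its tail goods in non-increasing order of value, and only while it was unacceptable. If it contains dust, it is therefore worth less than $13$, and $\bar v(B)<13+\frac\lambda3(7-2\lambda)<15$. If it contains no dust, $\bar v(B)=v(B)$.

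Finally, some bundle is unacceptable. If no bundle were worth more than $15$, we would get $\bar v(M)<15(n-1)+\frac{40}3$, contradicting the first claim.
\end{proof}

Let $\mathcal B'$ be $\mathcal B$ without the pairs made in steps (0) and (2a). It contains every unacceptable bundle, so it is nonempty.

\begin{lemma}\label{lem:count}
If $f$ is defined by anchors that support $W$, and $f(Z)\le3$, then
\[
\sum_{B\in\mathcal B'}f(B)\ge|\mathcal B'|\,W-\tfrac12 .
\]
\end{lemma}
\begin{proof}
Each pair made in (0) or (2a) has value at most $15$ and contains no dust. Applying Lemma~\ref{lem:pair} to these pairs in turn gives a $(u,|\mathcal B'|)$-cover of the goods of $\mathcal B'$. By~\eqref{eq:ubar} and Lemma~\ref{lem:anchors}, each bundle of this cover has weight at least $W$. The phantom goods contribute at most $\frac12$.
\end{proof}

\subsection{Case 1: No Acceptable Pair Remains}

\begin{lemma}\label{lem:case1}
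The failure does not occur in Case~1.
\end{lemma}
\begin{proof}
The two heads of $L$ are together worth less than $12$, so the other heads paired in (1a) have values in $(3,6)$. Consider two of the nested pairs, with values $(x,y)$ and $(x',y')$, where $x\ge x'\ge y'\ge y$. Their totals differ by $|(x-x')-(y'-y)|<3$.

\paragraph{Suppose no triple is worth more than $15$ after (1b).}
By Lemma~\ref{lem:volume}, some bundle ends with value greater than $15$. Any such bundle received a pebble as its last good in (1c). It therefore contains at least four pebbles and is worth less than $12+Z=15+\lambda$. Also, since a pebble was still available after (1b), every triple consists of three pebbles.

Let $p(B)$ be the number of pebbles in $B$. We claim that every $B\in\mathcal B$ satisfies
\[
\bar v(B)+\lambda\bigl(3-p(B)\bigr)\le15 .
\]
For bundles grown from triples, this follows from the previous paragraph and Lemma~\ref{lem:volume}. A pair from (0) has $p(B)=2$ and $\bar v(B)\le15-\lambda$. For $L$ and the bundles allocated earlier, $p(B)\ge2$, and the left side is less than $\frac{40}3+1=15-\frac23$.

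Summing over $\mathcal B$ and using $p(M)\le3n$ gives $\bar v(M)<15n-\frac23$. This contradicts Lemma~\ref{lem:volume}.

\paragraph{Suppose some triple is worth more than $15$ after (1b).}
Let its pair have value $b$ and its third good value $z$. As $z<4$, we have $b>11$. Consider any unacceptable triple, with corresponding values $b'$ and $z'$. If $b'<b$, then $z'\ge z$, and $b'+z'>b-3+z>12$, which is false. Hence $b'>11$ and $z'<1$, and all goods available in (1c) are worth less than $1$. It follows that in every bundle grown from a triple, the tail goods either number at most one or have total value less than $2$.

Take the anchors $(Z,3)$ and $(6,\frac92-\lambda)$, whose losses are $\lambda$ and $\frac32+\lambda$, and let $W=12-2\lambda$. A multiset of weight less than $W$ has multiplicities at most $(3,0)$, $(2,1)$ or $(0,2)$. The corresponding losses are $3\lambda$, $\frac32+3\lambda$ and $3+2\lambda$, and none exceeds $15-W=3+2\lambda$. So the anchors support $W$, and their calibration $f$ has $f(Z)\le3$. We now bound the weights in $\mathcal B'$.
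\begin{itemize}
\item A bundle grown from a triple has weight at most $2(\frac92-\lambda)+3=W$.
\item A head of value $t$ has weight at most $t-\lambda$. So a bundle allocated earlier has weight less than $W$.
\item Both heads of $L$ are worth at least $b/2>\frac{11}2$, and $f(t)\le t-\lambda-1$ for $t\ge\frac{11}2$. So $f(L)<W-2$.
\end{itemize}
These bounds contradict Lemma~\ref{lem:count}.
\end{proof}

\subsection{Case 2: An Acceptable Pair Remains}

In this subsection, ``big'' and ``small'' refer to the heads available after step (0). Two of these are together worth more than $15-\lambda>14$, so the most valuable one has value $X>7$. A small head exists, since otherwise every pair would be acceptable and the divider would not fail. Let $Y$ be the largest value of a small head. Then $X+Y<(12-Z)+6=15-\lambda$. Since step (0) has ended,
\begin{equation}\label{eq:XY}
X+Y<12,\qquad\text{and hence}\qquad Z\le Y<5 .
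\end{equation}
After (2a), any two available big heads are together worth more than $15$. Bundles made in (2b) are worth less than $14$. By Lemma~\ref{lem:volume}, we are therefore in one of two situations:
\begin{enumerate}[label=(\Alph*),nosep]
\item step (2c) pairs two big heads;
\item it does not, and some addition in (2d) raises the value of a bundle above $15$.
\end{enumerate}

Let $z\le Z$ be the largest value of a tail good available after (2b), or $0$ if there is none. Let $z_0$ be the point of $[3,\frac{18}5]$ closest to $z$. Define
\[
a=6-z_0,\qquad\theta=\min\Bigl\{Y,\ 3+\frac a2\Bigr\},\qquad\rho=\min\Bigl\{a,\ \frac{15+a-3\theta}2\Bigr\},\qquad e=Y-\theta .
\]
These definitions and~\eqref{eq:XY} give
\begin{equation}\label{eq:params}
\frac{12}5\le a\le3,\qquad3-\frac a4\le\rho\le a,\qquad6-a\le Z\le\theta\le3+\frac a2,\qquad0\le e<2-\frac a2 .
\end{equation}
In particular, $\rho\ge\frac94$ and $e<\frac45$.

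\begin{lemma}\label{lem:support}
The anchors $(6-a,\rho)$, $(\theta,a)$ and $(12-\theta,a+\rho)$ support $W=2a+2\rho$.
\end{lemma}
\begin{proof}
We describe a multiset by its three multiplicities. Since $\frac34a\le\rho\le a$, each of
\[
(0,4,0),\ (1,3,0),\ (2,2,0),\ (4,1,0),\ (5,0,0),\ (0,2,1),\ (1,1,1),\ (3,0,1),\ (0,0,2)
\]
has weight at least $W$. So does $(2,0,1)$ when $\rho=a$. Thus every multiset of weight less than $W$ is contained in one listed in Table~\ref{tab:support}. The three losses are $6-a-\rho$, $\theta-a$ and $12-\theta-a-\rho$. The table rewrites each required inequality and verifies it using~\eqref{eq:params}.
\end{proof}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{lll}
\toprule
Multiset & Form of ``loss $\le15-W$'' & Reason\\
\midrule
$(0,3,0)$ & $2\rho\le15+a-3\theta$ & definition of $\rho$\\
$(1,2,0)$ & $2\theta+\rho\le9+a$ & $2\theta\le6+a$ and $\rho\le3$\\
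$(3,1,0)$ & $3+\theta\le2a+\rho$ & $3+\theta\le6+\frac a2\le3+\frac{7a}4\le2a+\rho$\\
$(4,0,0)$ & $a+\rho\ge\frac92$ & $a+\rho\ge3+\frac{3a}4\ge\frac{24}5$\\
$(0,1,1)$ & $\rho\le3$ & $\rho\le a\le3$\\
$(1,0,1)$ & $\theta\ge3$ & $\theta\ge Z$\\
$(2,0,1)$, if $\rho<a$ & $\theta+a+\rho\ge9$ & $\theta+a+\rho=\frac{15+3a-\theta}2\ge6+\frac{5a}4$\\
\bottomrule
\end{tabular}
\caption{The inequalities needed for Lemma~\ref{lem:support}.}\label{tab:support}
\end{table}

Let $f$ be the calibration defined by these three anchors.

\begin{observation}\label{obs:weights}
We have $f(Z)\le a\le3$, and the following bounds hold.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item Every head of $M$, of value $t$, has weight at most $t-6+a+\rho$.
\item Big heads have weight at most $a+\rho$, and small heads have weight at most $a+e$.
\item Tail goods available after \textup{(2b)} have weight at most $\rho$.
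\item All but at most one of the small heads available after \textup{(2b)} have weight at most $a$.
\end{enumerate}
\end{observation}
\begin{proof}
The bound on $f(Z)$ follows from $Z\le\theta$. Part (a) follows from the first anchor, since $t\ge Z\ge6-a$. Part (b) follows from $X<12-Y\le12-\theta$ and $Y=\theta+e$.

For (c), if $z\le\frac{18}5$, then $z\le6-a$, and we use the first anchor. Otherwise $a=\frac{12}5$. Then~\eqref{eq:params} forces $\rho=a$, and we use $f(Z)\le a$.

For (d), first let $z\ge3$. Since (2b) has ended, the second most valuable small head left, if there is one, is worth less than $\frac{12-z}2\le3+\frac a2$. It is thus worth at most $\theta$. Now let $z<3$. Then (B) is impossible, so (A) holds and $X>\frac{15}2$. Hence $Y<\frac92=3+\frac a2$ and $e=0$.
\end{proof}

\begin{lemma}\label{lem:case2}
The failure does not occur in Case~2.
\end{lemma}
\begin{proof}
We use Observation~\ref{obs:weights} throughout. A bundle allocated earlier has weight less than $12-2(6-a-\rho)=W$. A bundle made in (2b) has weight at most $3a+2e<2a+4<W$.

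For the bundles started in (2c), we cap the weight of each small head at $a$. By Observation~\ref{obs:weights}(d), this lowers the total weight by at most $e$. We show that each of these bundles then has weight at most $W$, and that an unacceptable one has weight less than $W-\frac12-e$. Since at least one is unacceptable, this contradicts Lemma~\ref{lem:count}.

We use one simple fact about (2d). If a bundle of value $12-\delta$ subsequently receives two or more goods, then their total value is less than $2\delta$. Indeed, all but the last are together worth less than $\delta$, and the last is worth no more than the first.

\paragraph{Situation (A).}
More than half of the heads in (2c) are big. So every pair contains a big head, and the last big head in the order is paired with another big head. Every other big head is worth more than $\frac{15}2$. A pair of big heads receives no tail goods and has weight at most $W$.

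Any other pair consists of a head worth more than $\frac{15}2$ and a small head of some value $y>3$. It falls short of $12$ by less than $\frac92-y$. Its weight is at most $2a+\rho$, and by Observation~\ref{obs:weights}(a) it is also at most $W+y-6$. If it receives at most one good, its final weight is at most $(2a+\rho)+\rho=W$. If it receives more, its final weight is less than
\[
W+y-6+(9-2y)<W .
\]
If it stays unacceptable, its final weight is less than $W+y-6+(\frac92-y)=W-\frac32<W-\frac12-e$.

\paragraph{Situation (B).}
Consider the moment just before an addition in (2d) raises a bundle above $15$. The added good has value in $(3,4)$ and goes to the least valuable bundle. So at this moment every bundle from (2c) is worth more than $11$, and every good added in (2d) so far is a pebble.

Define the \emph{core} of such a bundle to be its pair if the pair contains a big head. Otherwise the core is the pair together with its first tail good, which is already present because two small heads are worth less than $10$. A core has weight at most $2a+\rho=W-\rho$. Its value exceeds $9$, so one more pebble makes it acceptable.

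At this moment, therefore, each bundle is of one of two kinds. It may be a core plus one pebble, in which case it is complete and has weight at most $W$. Or it is a core alone, worth more than $11$. It then goes on to receive either at most one good, or goods of total value less than $2<\rho$. Its final weight is again at most $W$. If it stays unacceptable, it receives value less than $1$, and its weight is less than $W-\rho+1$. This suffices, because~\eqref{eq:params} gives
\[
\rho-1-e>\Bigl(3-\frac a4\Bigr)-1-\Bigl(2-\frac a2\Bigr)=\frac a4>\frac12 .\qedhere
\]
\end{proof}

\section{Putting the Pieces Together}\label{sec:together}

In this section, $n$, $m$ and the valuations are again those of the ordered input instance.

\begin{lemma}\label{lem:individual}
For any positive targets, Algorithm~\ref{alg:main} either gives every agent $i$ value at least $\frac45\tau_i$, or reports an agent whose target is not modest.
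\end{lemma}
\begin{proof}
Agents receive only acceptable bundles, and every reduction or completed round serves at least one agent. By Lemma~\ref{lem:witness}, an agent with a modest target who reaches the division phase has a witness at its start. She does not fail as a divider, by Lemma~\ref{lem:red} if she is red, and by Lemmas~\ref{lem:case1} and~\ref{lem:case2} if she is green.
\end{proof}

\maintheorem*
\begin{proof}
By Theorem~\ref{thm:ordered}, it suffices to treat ordered instances. The targets $\tau_i=\frac{30n}{30n-1}\Psi_i$ are all modest. By Lemma~\ref{lem:individual}, each agent receives value at least $\frac45\tau_i=\frac{24n}{30n-1}\Psi_i$.
\end{proof}

To reach $\frac45$, we do not need to know the maximin shares.

\begin{theorem}\label{thm:poly}
For additive valuations, a $\frac45$-\MMS{} allocation can be computed in strongly polynomial time.
\end{theorem}
\begin{proof}
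Start with $\tau_i=v_i(\{g_n,\dots,g_m\})$. Every partition into $n$ bundles has a bundle that avoids $g_1,\dots,g_{n-1}$, so $\Psi_i\le\tau_i$. Also $\Psi_i\ge v_i(g_n)$, so $\tau_i\le m\Psi_i$.

Run Algorithm~\ref{alg:main}. If it reports agent $i$, multiply $\tau_i$ by $1-\frac1{30n}$ and start again. By Lemma~\ref{lem:individual}, the old target was not modest, so the new one still exceeds $\Psi_i$. Each agent is therefore reported at most $30n\ln m$ times, and one of the first $O(n^2\log m)$ runs succeeds. That run gives each agent value at least $\frac45\tau_i\ge\frac45\Psi_i$.

A run consists of at most $n$ reductions and rounds. Each uses a number of arithmetic operations and comparisons polynomial in $n$ and $m$, and at most one matching computation. The transformations of Theorem~\ref{thm:ordered} use only polynomially many comparisons. Each target is a sum of input values times a power of $1-\frac1{30n}$ with exponent $O(n\log m)$, so all numbers have polynomial length.
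\end{proof}

Finally, we show that $\frac45$ is not the optimal constant. This is the only place where we use the theorem of Feige and Grinberg~\cite{FG26a} (see also~\cite{LLTWZ26}): for every $\alpha<1$ there is an $n_\alpha$ such that every additive instance with at least $n_\alpha$ agents has an $\alpha$-\MMS{} allocation.

\begin{corollary}
There is an absolute constant $c>0$ such that every instance with additive valuations has a $(\frac45+c)$-\MMS{} allocation.
\end{corollary}
\begin{proof}
Let $n_0=n_{5/6}\ge1$ and $\alpha_0=\frac{24n_0}{30n_0-1}$, so that $\frac45<\alpha_0<\frac56$. An $\alpha_0$-\MMS{} allocation exists by the cited theorem if $n\ge n_0$, and by Theorem~\ref{thm:main} if $n<n_0$.
\end{proof}

Together with the upper bound of~\cite{EG26}, this places the optimal constant in $(\frac45,\frac{20}{21}]$. Its exact value remains open.

\end{document}
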